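# The approximability of fleet sizing under a latency deadline

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vehicles leave a common depot, and every customer must be reached by time $D$. Minimizing the number of vehicles is the distance-constrained vehicle routing problem (DVRP). It is the fleet-sizing form of the max-min fair traveling repairman problem. Whether it admits a constant-factor approximation has been open. We show that it does not, unless P = NP, and that its approximability is $(\log\log D)^{\Theta(1)}$. First, for an absolute constant $\gamma>0$ and every sufficiently large fixed $D$, approximation within $(\log\log D)^\gamma$ is NP-hard. Second, the configuration linear program has integrality gap $\Omega(\sqrt{\log\log D})$. Finally, we give a deterministic $O((\log\log D)^2)$-approximation algorithm, an exponential improvement on the $O(\log D/\log\log D)$ guarantee of Friggstad and Swamy.

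## 1. Introduction

The traveling repairman problem (TRP) evaluates a route by the time its customers wait. Blanchard, Jacquillat and Jaillet [1] obtained constant-factor estimates and algorithms for the TRP and the $k$-TSP on random planar points. They also examined two design questions: how large a fleet should be when waiting is costly, and how to serve customers under max-min fairness, where only the longest wait counts.

This paper joins the two questions in an arbitrary metric: how many vehicles are needed so that nobody waits longer than $D$? The neighboring problems all have constant-factor approximations. One can approximate the total or maximum latency of a given fleet, or the number of customers that one vehicle reaches by a deadline. We prove that fleet sizing is an exception, and we determine the growth of its approximation ratio up to a constant exponent.

### 1.1. Related work

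Constant-factor algorithms for total latency are known for one vehicle [2, 4] and for any number of vehicles [5, 12]. For a given fleet, maximum latency is approximated by splitting a tour [7]. For one vehicle with a deadline, maximizing the reward collected is the orienteering problem, which has a constant-factor approximation [3].

Worst-case analysis of the DVRP goes back to Li, Simchi-Levi and Desrochers [9]. Greedy set covering with an orienteering subroutine gives ratio $O(\log n)$. Nagarajan and Ravi [11] obtained ratio 2 on trees. In general metrics, they obtained ratio $O(\log(1/\varepsilon))$ when the deadline may be exceeded by a factor $1+\varepsilon$, and hence $O(\log D)$ for integer distances.

The closest work is that of Friggstad and Swamy [8]. They gave a constant-factor approximation when each customer's wait may exceed its distance from the depot by a common additive amount. From it they derived an $O(\log D/\log\log D)$ approximation and integrality gap bound for the DVRP. To our knowledge, this was the best guarantee in terms of $D$, and no superconstant lower bound was known for either the approximation ratio or the gap.

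Our algorithm uses their rounding theorem as a subroutine. Our hardness proof starts from the set cover reduction of Lund and Yannakakis [10], applied to the games of Feige [6] and Raz [13].

### 1.2. Contributions and outline

We prove three results.

– **Hardness** (Section 3). No constant ratio is achievable unless P = NP. The hardness factor is a fixed power of $\log\log D$, even when $D$ is a constant.

– **Integrality gap** (Section 3). Unconditionally, the configuration relaxation can underestimate the fleet size by a factor $\Omega(\sqrt{\log\log D})$.

– **Approximation** (Section 4). A polynomial-time algorithm achieves ratio $O((\log\log D)^2)$. It also achieves a ratio that is polylogarithmic in the optimal fleet size.

Section 2 defines the model and explains the ideas behind these results.

## 2. Setup, overview, and implications

### 2.1. Setup and preliminaries

An instance consists of a depot $o$, a set $V$ of $n$ customers, an integer-valued metric $c$ on $V\cup\{o\}$, and an integer deadline $D\ge\max_v c(o,v)$. A *route* is a path starting at $o$. It is *feasible* if its length is at most $D$. We write OPT for the least number of feasible routes that cover $V$. Logarithms are in base 2, and $[N]=\{1,\dots,N\}$.

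Some authors require closed tours. A closed tour of length at most $2D$ splits into two feasible routes, and a feasible route closes into such a tour. Our results therefore hold for that version too, up to a factor 2.

A *fractional cover* assigns weights $x_P\ge0$ to feasible routes so that
$$\sum_{P\ni v}x_P\ge1\qquad\text{for all }v\in V.$$
Its *value* is $\sum_Px_P$. The least value is denoted LP, and the integrality gap of the instance is $\mathrm{OPT}/\mathrm{LP}$.

The *slack* of a customer and the *regret* of a route $P$ ending at $u$ are
$$\sigma_v=D-c(o,v),\qquad \rho(P)=c(P)-c(o,u).$$
By the triangle inequality, regret is nondecreasing along the prefixes of a route, and skipping customers does not increase it.

The algorithm relies on two published results.

**Lemma 1 (Friggstad and Swamy [8]).** *There are an absolute constant $C_0$ and a polynomial-time algorithm with the following property. The input is $R>0$, a nonempty set $S\subseteq V$, and a list of routes of regret at most $R$, with nonnegative weights of total $\tau$, that cover each customer of $S$ with weight at least 1. The output is at most $C_0\tau$ routes on $S\cup\{o\}$, each of regret at most $R$, that cover $S$.*

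**Lemma 2 (Blum et al. [3]).** *Given polynomially bounded nonnegative integer rewards on the customers, one can find in polynomial time a feasible route whose reward is at least one quarter of the maximum.*

### 2.2. Main results

Theorems 1 and 3 place the best polynomial-time ratio between $(\log\log D)^\gamma$ and $O((\log\log D)^2)$, assuming P $\ne$ NP. Theorems 2 and 3 place the worst integrality gap between $\Omega(\sqrt{\log\log D})$ and $O((\log\log D)^2)$.

The obstacle to a reduction from set cover is that routes, unlike sets, can be spliced at a common customer. Indeed, Lemma 1 shows that routes with a common regret bound can be rounded at constant loss. We therefore use tracks of $K$ colors whose regrets differ widely. A vehicle can change to a track of lower regret, but the edges of that track skip so many customers that the change does not help.

A second ingredient gives each color its own budget of vehicles. We repeat the construction at many scales of slack. A vehicle that incurs a large regret cannot go on to customers with much smaller slack. A maximal-function argument then shows that a small fleet is short of every color at some scale.

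The algorithm rests on the same relation between regret and slack. If routes are sorted by regret, those that can visit a given customer lie in a prefix of the order. Every prefix is a union of few dyadic intervals, and each interval can be rounded separately.

### 2.3. Implications for fleet sizing

The difficulty comes from customers whose slacks differ by many orders of magnitude. An operator who tolerates a relative delay of $\varepsilon$ removes most of these scales. Corollary 1 shows that the approximability is then $(\log\log(1/\varepsilon))^{\Theta(1)}$, compared with the guarantee $O(\log(1/\varepsilon))$ of [11]. The lower bound computed by column generation is likewise accurate up to a very slowly growing factor, but not up to a universal constant.

## 3. Lower bounds

Deciding whether one vehicle suffices contains the Hamiltonian path problem, which rules out ratios below 2. This section proves that the ratio must be unbounded.

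**Theorem 1.** *There is an absolute constant $\gamma>0$ with the following properties.*

1. *For every sufficiently large fixed integer $D$, it is NP-hard to approximate the DVRP with deadline $D$ within a factor $(\log\log D)^\gamma$. In particular, no constant-factor approximation exists unless* P = NP.
2. *When $D$ is part of the input, no polynomial-time algorithm has ratio $(\log n)^\gamma$, unless* NP *has randomized quasi-polynomial-time algorithms.*

**Theorem 2.** *For every sufficiently large $D$, some instance with deadline $D$ satisfies $\mathrm{OPT}/\mathrm{LP}=\Omega(\sqrt{\log\log D})$.*

### 3.1. Covering with a budget for each color

A *partition system* with parameters $(K,d,m)$ consists of a set $E$ with $|E|\le md$ and $K$ partitions of $E$, all of whose parts have size at most $d$. The parts of the $k$-th partition have *color* $k$.

The system is *coverable* if $E$ can be covered using at most $m$ parts of each color. For a positive integer $g$, it is *$g$-resistant* if every selection of at most $gm$ parts of each color leaves at least $rm$ elements uncovered, where
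$$r=g3^K+2.\tag{1}$$

The next lemma follows from standard hardness results. Its proof is in the Appendix.

**Lemma 3.** *For each integer $g\ge2$ there are $K$ and $d$, with $K\le g^{O(1)}$ and $\log d\le g^{O(1)}$, such that the following holds. A formula of size $s$ can be transformed, in time $s^{O(\log g)}2^{g^{O(1)}}$, into a partition system with parameters $(K,d,m)$ for some $m$. The system is coverable if the formula is satisfiable, and $g$-resistant otherwise.*

### 3.2. A mixing lemma

Fix $K$ and $d$, and set
$$B=4K9^Kd^3,\qquad M=B^K.$$
The integers $0,\dots,M-1$ are called *slots*. For $0\le k\le K$, a *$k$-block* is a set of slots of the form $\{aB^k,\dots,(a+1)B^k-1\}$. Let $J_k(t)$ be the $k$-block containing slot $t$. For $k\in[K]$, define
$$Y_k=\mathbb Z_d\times[4B^{k-1}],\qquad T_k=|Y_k|=4dB^{k-1}.$$

**Lemma 4.** *There are maps $\pi_k$ from the slots to $Y_k$, for $k\in[K]$, with the following properties.*

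1. *The second coordinate of $\pi_k$ is injective on every $(k-1)$-block.*
2. *Choose any set $A_{k,J}\subseteq Y_k$ for each $k\in[K]$ and each $k$-block $J$. Call a slot $t$* light *if $|A_{k,J_k(t)}|\le T_k/2$ for all $k$. Call it* missed *if $\pi_k(t)\notin A_{k,J_k(t)}$ for all $k$. Then*
$$\#\{\text{missed slots}\}\ \ge\ 3^{-K}\Big(\#\{\text{light slots}\}-\frac Md\Big).\tag{2}$$

*Moreover, one can sample, in time polynomial in $M$, maps that always satisfy the first property and satisfy the second with probability at least $0.9$.*

**Proof.** Choose all first coordinates independently and uniformly. Independently for each $k$ and each $(k-1)$-block, choose the second coordinates by a uniformly random injection. The first property then holds.

Fix the sets $A_{k,J}$, and reveal the maps one slot at a time. Given the past, $\pi_k(t)$ is uniform on a subset of $Y_k$ of size at least $3T_k/4$, independently for different $k$. If $t$ is light, each event $\pi_k(t)\in A_{k,J_k(t)}$ thus has conditional probability at most $2/3$. Hence a light slot is missed with conditional probability at least $3^{-K}$.

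The number of missed slots therefore dominates a binomial variable with one trial per light slot and success probability $3^{-K}$. Put $\eta=3^{-K}/d$. By Hoeffding's inequality, (2) fails with probability at most
$$\exp(-2\eta^2M)=\exp(-8dKB^{K-1}).$$
The number of choices of the sets $A_{k,J}$ is
$$2^{\sum_kB^{K-k}T_k}=2^{4dKB^{K-1}}.$$
A union bound gives a total failure probability of at most $e^{-4}$. ∎

### 3.3. The routing instance

Fix a partition system and maps as in Lemma 4. We first build one *stage*, a multigraph whose vertices have positions in $\{0,\dots,2M\}$.

**Customers and junctions.** For each $e\in E$ and slot $t$, there is a customer $(e,t)$ at position $2t+1$. For each color $k$, there is a junction of color $k$ at every position that is a multiple of $2B^k$. All junctions at position 0 are identified to form the *entrance*, and all those at position $2M$ are identified to form the *exit*. The other junctions are distinct vertices.

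**Tracks.** For each color $k$, give the elements of each part distinct indices $i_k(e)\in\mathbb Z_d$. There is a track $(k,J,S,y)$ for every $k$-block $J$, every part $S$ of color $k$, and every $y\in Y_k$. Its customers are the pairs $(e,t)$ with
$$e\in S,\qquad t\in J,\qquad \pi_k(t)+(i_k(e),0)=y.$$
The track is a path of edges of color $k$. It starts at the color-$k$ junction just before $J$, visits its customers by increasing position, and ends at the color-$k$ junction just after $J$. Finally, an uncolored *bypass* edge joins the entrance to the exit.

Two properties follow from the construction and the first part of Lemma 4.

- **(P1)** Every customer lies on exactly one track of each color.
- **(P2)** A track of color $k$ has at most one customer in each $(k-1)$-block.

In particular, the two ends of every edge have different positions. A traversal of an edge is *forward* if it increases the position, and *backward* otherwise.

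**Lemma 5.** *Suppose a forward path in a stage uses only edges of colors at least $k$. Then the customers it visits in any one $k$-block lie on a single track of color $k$.*

**Proof.** No junction of color at least $k$ lies strictly inside a $k$-block. The path cannot meet any other junction there, since all edges at such a junction have color less than $k$. Thus consecutive customers of the path within the block are joined by an edge. By (P2), an edge of color greater than $k$ never joins two customers of the same $k$-block. All these edges therefore have color $k$, and (P1) gives the claim. ∎

**Chaining the stages.** Put
$$w_0=0,\qquad w_k=T_1+\dots+T_k,\qquad w=w_K,\qquad \Lambda=7M.$$
Since $B\ge8d$,
$$w_k+1\le2T_k\quad(k\in[K]),\qquad w\le M.\tag{3}$$

Take $w$ copies of the stage, numbered $j=2w,2w-1,\dots,w+1$. Join the exit of each stage to the entrance of the next by an uncolored edge. The depot is the entrance of stage $2w$.

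A vertex $x$ at position $p$ in stage $j$ has *height*
$$h(x)=(3M-p)\Lambda^j\in[M\Lambda^j,\,3M\Lambda^j].$$
An edge $xy$ has length $|h(x)-h(y)|$ plus a *toll*. The toll is $\Lambda^{j-w_k}$ for an edge of color $k$ in stage $j$, and zero for an uncolored edge. The metric is the shortest-path distance, restricted to the depot and the customers. The deadline is
$$D=h(o)=3M\Lambda^{2w}.$$
By (3),
$$\log\log D=O(\log M)=O(K^2+K\log d).\tag{4}$$

We regard routes as walks in this graph. The *excess* of a walk from $o$ to $z$ is its length minus $h(o)-h(z)$. It equals the total toll paid plus twice the total height climbed. The walk is feasible exactly when its excess is at most $h(z)$. Every customer of stage $j$ is reachable by the deadline: bypassing the earlier stages and then following color 1 incurs excess at most $2M\Lambda^{j-1}$.

If a feasible walk passes through $x$, then it has length at most $h(x)$ after $x$. Its final height is therefore at most $2h(x)$, and so is its excess. Consequently,
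$$\text{a feasible walk that meets stage }j\text{ has excess at most }6M\Lambda^j<\Lambda^{j+1}.\tag{5}$$

**Lemma 6.** *Select at most $m$ parts of each color. There is a fleet of at most $2wm$ feasible walks that traverses, in every stage, all tracks of all selected parts. Each walk uses at most one color in each stage. In particular, $\mathrm{OPT}\le2wm$ if the system is coverable.*

**Proof.** Form teams $i=2,\dots,2w$, each with $m$ vehicles. In stage $j$, team $i$ works on color $k$ if
$$w_{k-1}\le j-i<w_k.$$
It takes the bypass if $j-i\ge w$, and it stops at the exit of the last stage in which it works.

In each stage, exactly $T_k$ teams work on color $k$. Each $k$-block has at most $mT_k$ tracks belonging to selected parts of that color. These tracks have the same two end junctions, so the $mT_k$ vehicles can traverse all of them, one block after another. Spare vehicles take any track of color $k$.

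Team $i$ works in at most $w$ stages, and each of its vehicles uses at most $2M$ edges per stage. Every toll it pays is $\Lambda^{j-w_k}\le\Lambda^{i-1}$. The excess of the vehicle is thus at most
$$2Mw\Lambda^{i-1}\le M\Lambda^i.$$
It stops in a stage $j\ge i$, at height at least $M\Lambda^i$. Its walk is therefore feasible. ∎

We now bound the fleet size from below. A vehicle with positive excess $X$ has *type* $\lfloor\log_\Lambda X\rfloor$.

**Lemma 7.** *Suppose the system is $g$-resistant, and consider any feasible fleet covering all customers. For every stage $j$, there is $k\in\{0,\dots,K\}$ such that more than $\frac14gm(w_k+1)$ vehicles have type in $\{j-w_k,\dots,j\}$.*

**Proof.** Suppose this fails for stage $j$. We show that some customer of the stage is not visited. By (5), every vehicle that visits one of its customers has type at most $j$.

*Vehicles that move backward.* A vehicle that traverses an edge of stage $j$ backward has excess at least $2\Lambda^j$, and so has type $j$. The case $k=0$ of our assumption bounds the number of these vehicles by $gm/4$. After first reaching the stage, each travels at most $3M\Lambda^j$. Every edge of the stage has length at least $\Lambda^j$. Together, these vehicles therefore visit at most
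$$\tfrac34\,gmM\tag{6}$$
customers of the stage.

*The other vehicles.* Any other vehicle that visits a customer of the stage follows a single forward path in it. Call it a *color-$k$ vehicle* if the least color on this path is $k$. It pays a toll $\Lambda^{j-w_k}$, so its type is in $\{j-w_k,\dots,j\}$. By our assumption and (3), there are at most $gmT_k/2$ color-$k$ vehicles.

For each color-$k$ vehicle and each $k$-block in which it visits customers, mark the track given by Lemma 5. Every customer visited by these vehicles lies on a marked track.

Call a part $S$ of color $k$ *heavy in the $k$-block $J$* if more than $T_k/2$ of the tracks $(k,J,S,y)$ are marked. At most $gm$ parts of color $k$ are heavy in $J$. Call a customer $(e,t)$ *exposed* if, for every $k$, the color-$k$ part containing $e$ is not heavy in $J_k(t)$. By resistance, each slot has at least $rm$ exposed customers. There are thus at least $rmM$ in total.

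Fix $e\in E$, and let $S_k$ be its part of color $k$. Apply Lemma 4 to the sets
$$A_{k,J}=\{\,y-(i_k(e),0):\ (k,J,S_k,y)\text{ is marked}\,\}.$$
A slot $t$ is light exactly when $(e,t)$ is exposed. It is missed exactly when $(e,t)$ lies on no marked track. Sum (2) over $e$ and use $|E|\le md$. The number of customers on no marked track is at least
$$3^{-K}\Big(rmM-\frac{|E|M}{d}\Big)\ \ge\ 3^{-K}(r-1)mM\ >\ gmM,$$
where the last step uses (1). This exceeds (6), so some customer is not visited. ∎

**Lemma 8.** *If the system is $g$-resistant, then $\mathrm{OPT}>gwm/4$.*

**Proof.** We use the covering argument behind the one-sided Hardy–Littlewood maximal inequality. For each stage $j$, Lemma 7 gives an interval $I_j$ of integers, with right end $j$, such that more than $\frac14gm|I_j|$ vehicles have type in $I_j$.

Select $I_{2w}$. After selecting an interval with left end $a$, select $I_{a-1}$ if $a-1>w$, and stop otherwise. The selected intervals are disjoint and cover $\{w+1,\dots,2w\}$. Adding their vehicle counts gives the bound. ∎

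### 3.4. Proofs of the lower bounds

The deadline of an instance can be raised from $D$ to any integer $D'>D$ without changing OPT or LP. It suffices to add $D'-D$ to the distance from the depot to each customer.

**Proof of Theorem 1.** Apply the construction to the system of Lemma 3. By Lemmas 6 and 8, a satisfiable formula gives $\mathrm{OPT}\le2wm$, and an unsatisfiable one gives $\mathrm{OPT}>gwm/4$. An algorithm with ratio $g/8$ distinguishes the two cases.

The deadline $D(g)$ depends only on $g$. By (4), there is an absolute constant $a$ with $\log\log D(g)\le g^a$. Given a large fixed $D$, take $g=\lfloor(\log\log D)^{1/a}\rfloor$ and raise the deadline to $D$. Then $K$ and $d$ are constants, so the maps of Lemma 4 can be found by exhaustive search in constant time. The reduction is deterministic and polynomial. For large $D$ we have $g/8\ge(\log\log D)^{1/(2a)}$, which proves the first claim.

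For the second claim, take $g=\lceil\log s\rceil$, where $s$ is the size of the formula, and sample the maps. All lengths have $O(M\log M)$ bits. The reduction runs in time $2^{(\log s)^{O(1)}}$ and is correct with probability at least $0.9$. Since $\log n\le(\log s)^{O(1)}$, we have $g/8\ge(\log n)^\gamma$ for a small enough absolute $\gamma$ and all large $s$. ∎

**Proof of Theorem 2.** Let $K$ be large and even, and put $g=K/2$, $m=1$ and $d=12^K$. Let $E$ have $d$ elements. Give each $e\in E$ an independent uniform label $(e_1,\dots,e_K)\in[K]^K$. The $k$-th partition groups the elements by the value of $e_k$.

There are at most $2^{K^2}$ ways to select at most $K/2$ values in each coordinate. For each selection, the number of uncovered elements is binomial with mean at least $6^K$. It is less than $6^K/2$ with probability at most $\exp(-6^K/8)$. Since $6^K/2\ge r$ for large $K$, some choice of labels gives a $g$-resistant system. Lemma 8 yields $\mathrm{OPT}>Kw/8$.

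For each $b\in[K]$, apply Lemma 6 with the part of value $b$ selected in every color. Give weight $1/K$ to each vehicle of each of the $K$ resulting fleets. For every color $k$, a customer $(e,t)$ is visited by a vehicle of fleet $e_k$ that works on color $k$ in its stage. These are $K$ different vehicles, so we obtain a fractional cover. Hence $\mathrm{LP}\le2w$.

The gap exceeds $K/16$, and (4) gives $\log\log D=O(K^2)$. For a prescribed deadline, choose the largest even $K$ that fits and raise the deadline. ∎

## 4. Upper bound

A first algorithm groups the customers by the order of magnitude of their slack and applies Lemma 1 to each group. It may pay for a fractional route once per group, which gives ratio $O(\log D)$. We group the routes instead, so that each is paid for only a few times.

**Theorem 3.** *The DVRP has a deterministic polynomial-time algorithm with approximation ratio*
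$$O\big(\log^2(2+\min\{\log D,\ \mathrm{OPT}\})\big).$$
*Moreover, $\mathrm{OPT}/\mathrm{LP}=O((\log\log D)^2)$ for $D\ge4$.*

### 4.1. Fractional covers, regret and slack

We obtain a fractional cover by the usual multiplicative-weights argument.

**Lemma 9.** *A fractional cover of value $O(\mathrm{OPT})$ can be computed in polynomial time.*

**Proof.** Let $T=\lceil\log n\rceil+1$. We choose routes one at a time. A customer visited by $a$ of the routes chosen so far has reward $2^{T-a}$ if $a<T$, and reward zero otherwise. While some reward is positive, choose the next route by Lemma 2.

Some route of an optimal solution carries at least a $1/\mathrm{OPT}$ share of the total reward. Each step therefore multiplies the total by at most $1-1/(8\,\mathrm{OPT})$. The total is an integer that starts at $n2^T\le4^T$, so the process ends after $O(T\cdot\mathrm{OPT})$ steps. Every customer is then on at least $T$ chosen routes. Give each chosen route weight $1/T$. ∎

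**Lemma 10.** *(i) If a feasible route $P$ visits $v$, then $\rho(P)\le2\sigma_v$. (ii) The customers of a route of regret at most $R$ can be divided among at most four routes of regret at most $R/4$.*

**Proof.** (i) The part of $P$ after $v$ has length at most $\sigma_v$. The last customer of $P$ is thus at distance at least $c(o,v)-\sigma_v=D-2\sigma_v$ from the depot. Since $c(P)\le D$, the claim follows.

(ii) Let $\rho_u$ be the regret of the prefix ending at $u$. These numbers are nondecreasing and lie in $[0,R]$. Cut the route into at most four segments, on each of which they vary by at most $R/4$. Going directly from $o$ to the first customer $u$ of a segment, and following it to its last customer $v$, gives regret $\rho_v-\rho_u\le R/4$. ∎

### 4.2. Dyadic rounding

**Lemma 11.** *Consider weighted routes of total weight $\tau$, divided into groups $\mathcal G_1,\dots,\mathcal G_N$, and thresholds $0<R_1\le\dots\le R_N$. Assume that:*

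- *every route in $\mathcal G_i$ has regret at most $R_i$;*
- *every customer $v$ is covered with weight at least $1/2$ by the groups with $R_i\le4\sigma_v+1$.*

*Then $O(\tau\log^2(2N))$ feasible routes covering $V$ can be found in polynomial time.*

**Proof.** Let $L=\lfloor\log N\rfloor+1$. A *dyadic interval* is a subset of $[N]$ of the form $\{a2^b+1,\dots,(a+1)2^b\}$ with integers $a,b\ge0$. Every prefix of $[N]$ is a disjoint union of at most $L$ dyadic intervals. Every index lies in at most $L$ dyadic intervals.

For a customer $v$, the indices with $R_i\le4\sigma_v+1$ form a prefix. Some dyadic interval $I$ in its decomposition covers $v$ with weight at least $1/(2L)$. Assign $v$ to that interval.

Let $V_I$ be the set of customers assigned to $I$, and let $\tau_I$ be the total weight of the groups in $I$. If $V_I\neq\emptyset$, multiply the weights in these groups by $2L$, and apply Lemma 1 to $V_I$ with $R=R_{\max I}$. Then apply Lemma 10(ii). This gives at most $8C_0L\tau_I$ routes that cover $V_I$, visit no other customer, and have regret at most $R_{\max I}/4$.

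If such a route ends at $v$, its length is at most
$$c(o,v)+\tfrac14R_{\max I}\le c(o,v)+\sigma_v+\tfrac14=D+\tfrac14.$$
Lengths are integers, so the route is feasible. The total number of routes is at most
$$8C_0L\sum_I\tau_I\le8C_0L^2\tau.\qquad∎$$

**Proof of Theorem 3.** Start from a fractional cover of value $\tau$. We group its routes in two ways.

*By magnitude of regret.* Let $N=\lceil\log D\rceil+1$ and $R_i=2^{i-1}$. Put each route $P$ in the first group with $R_i\ge\rho(P)$. If $P$ visits $v$, Lemma 10(i) gives
$$R_i\le\max\{1,2\rho(P)\}\le4\sigma_v+1.$$
Lemma 11 therefore yields $O(\tau\log^2(2+\log D))$ routes. Applied to an optimal fractional cover, this proves the bound on the integrality gap.

*By weight.* Sort the routes by regret. Cut the list into $N=\lceil2\tau\rceil$ consecutive groups of weight at most $1/2$, sharing the weight of a route between groups where necessary. Let $R_i$ be the larger of 1 and the greatest regret in $\mathcal G_i$.

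Fix a customer $v$, and suppose that $i$ is the first index with $R_i>4\sigma_v+1$. All routes in later groups have regret greater than $2\sigma_v$, so none of them visits $v$. Group $i$ has weight at most $1/2$. The earlier groups thus cover $v$ with weight at least $1/2$. If there is no such index, the covering condition is immediate. Lemma 11 yields $O(\tau\log^2(2+\tau))$ routes.

Apply both roundings to the cover of Lemma 9, and return the smaller fleet. ∎

### 4.3. Relaxed deadlines

**Corollary 1.** *For $0<\varepsilon\le1/4$, one can cover all customers in polynomial time with $O((\log\log(1/\varepsilon))^2)\cdot\mathrm{OPT}$ routes of length at most $(1+\varepsilon)D$. For every sufficiently small fixed $\varepsilon$, doing so with at most $(\log\log(1/\varepsilon))^{\gamma/2}\cdot\mathrm{OPT}$ routes is NP-hard. Here* OPT *refers to the deadline $D$.*

**Proof.** Take the fractional cover of Lemma 9 for deadline $D$, and measure slacks with respect to $D'=D+\lfloor\varepsilon D\rfloor$. Group the routes by magnitude of regret, with thresholds
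$$R_i=2^{i-1}\max\{1,\lfloor\varepsilon D\rfloor\}.$$
Only $O(\log(1/\varepsilon))$ groups are needed. Every slack is now at least $\lfloor\varepsilon D\rfloor$, so $R_1\le4\sigma_v+1$ for all $v$. A route $P$ in a later group $i$ satisfies $R_i\le2\rho(P)\le4\sigma_v$ for each of its customers. Lemma 11 gives the upper bound.

For the lower bound, apply Theorem 1 with $D=\lceil1/\varepsilon\rceil-1$. Since $\varepsilon D<1$ and lengths are integers, every route of length at most $(1+\varepsilon)D$ is feasible. ∎

## 5. Conclusion

We showed that the smallest fleet meeting a common latency deadline cannot be approximated within any constant factor unless P = NP. Both the approximation threshold and the integrality gap of the configuration relaxation are $(\log\log D)^{\Theta(1)}$.

The exponent remains undetermined. For the integrality gap it lies between $1/2$ and $2$, and we have not optimized the hardness exponent $\gamma$. Our lower bounds use specially constructed metrics, so they do not decide whether a constant ratio is possible in the Euclidean plane.

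## References

[1] M. Blanchard, A. Jacquillat, P. Jaillet. Probabilistic bounds on the $k$-traveling salesman problem and the traveling repairman problem. arXiv:2211.11063, 2022.

[2] A. Blum, P. Chalasani, D. Coppersmith, B. Pulleyblank, P. Raghavan, M. Sudan. The minimum latency problem. *STOC*, 1994.

[3] A. Blum, S. Chawla, D. Karger, T. Lane, A. Meyerson, M. Minkoff. Approximation algorithms for orienteering and discounted-reward TSP. *SIAM Journal on Computing* 37, 2007.

[4] K. Chaudhuri, B. Godfrey, S. Rao, K. Talwar. Paths, trees, and minimum latency tours. *FOCS*, 2003.

[5] J. Fakcharoenphol, C. Harrelson, S. Rao. The $k$-traveling repairmen problem. *ACM Transactions on Algorithms* 3, 2007.

[6] U. Feige. A threshold of $\ln n$ for approximating set cover. *Journal of the ACM* 45, 1998.

[7] G. Frederickson, M. Hecht, C. Kim. Approximation algorithms for some routing problems. *SIAM Journal on Computing* 7, 1978.

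[8] Z. Friggstad, C. Swamy. Approximation algorithms for regret-bounded vehicle routing and applications to distance-constrained vehicle routing. *STOC*, 2014.

[9] C.-L. Li, D. Simchi-Levi, M. Desrochers. On the distance constrained vehicle routing problem. *Operations Research* 40, 1992.

[10] C. Lund, M. Yannakakis. On the hardness of approximating minimization problems. *Journal of the ACM* 41, 1994.

[11] V. Nagarajan, R. Ravi. Approximation algorithms for distance constrained vehicle routing problems. *Networks* 59, 2012.

[12] I. Post, C. Swamy. Linear programming-based approximation algorithms for multi-vehicle minimum latency problems. *SODA*, 2015.

[13] R. Raz. A parallel repetition theorem. *SIAM Journal on Computing* 27, 1998.

## Appendix. Proof of Lemma 3

A *projection game* consists of a bipartite graph, a left alphabet $\Sigma$, a right alphabet $\Sigma'$, and a map $p_{uv}:\Sigma\to\Sigma'$ for each edge $uv$. A labeling satisfies $uv$ if $p_{uv}$ sends the label of $u$ to the label of $v$. The value of the game is the largest fraction of edges that a labeling satisfies.

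We use the following consequence of the PCP theorem and parallel repetition [6, 13]. There is an absolute constant $\alpha>0$ such that, for every integer $q\ge1$, a formula of size $s$ can be transformed in time $s^{O(q)}$ into a projection game with these properties:

- the left and right degrees are $3^q$ and $5^q$, and the alphabets have sizes $7^q$ and $2^q$;
- the value is 1 if the formula is satisfiable, and at most $2^{-\alpha q}$ otherwise.

Replace each left vertex by $3^q$ copies and each right vertex by $5^q$ copies, joining all copies of adjacent vertices. The graph becomes regular of degree $15^q$. The value does not change, since a labeling of the copies induces one of the original game by choosing a random copy of each vertex. Let $m$ be the number of vertices of the new game.

Put $G=2g+1$, and choose $q=O(\log g)$ with $2^{-\alpha q}<1/(8G^2)$.

**Step 1: set cover.** Following [10], create an element $(uv,z)$ for each edge $uv$ and each $z\in\{0,1\}^{\Sigma'}$. A left vertex $u$ and a label $x$ give the set of elements $(uv,z)$ with $z_{p_{uv}(x)}=0$. A right vertex $v$ and a label $y$ give the set of elements $(uv,z)$ with $z_y=1$.

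Every set has size at most $d_0=15^q2^{2^q}$, and there are at most $md_0$ elements. Each element lies in at most $f=7^q+2^q$ sets. It also lies in at least one: in a right set if $z\ne0$, and in a left set if $z=0$.

A labeling that satisfies all edges gives a cover with $m$ sets. Conversely, a cover with at most $Gm$ sets gives each vertex a list of labels. The two lists on any edge contain a consistent pair. Otherwise, let $z$ be the indicator of the projections of the left list; the element $(uv,z)$ would be uncovered.

By regularity, the two lists have total size at most $4G$ on at least half of the edges. Choosing each label uniformly from its list satisfies such an edge with probability at least $1/(4G^2)$. The value is then at least $1/(8G^2)$. Hence, if the formula is unsatisfiable, every cover has more than $Gm$ sets.

**Step 2: colors.** Let $K=2f$, and let $r$ be given by (1). The set $E$ consists of all triples $(e,\iota,i)$ in which

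- $e$ is an element of the set cover instance,
- $\iota$ is an injection from the family of sets containing $e$ into $[K]$, and
- $i\in[r+Kg]$.

For a set $S$ and a color $k$, let
$$S^k=\{(e,\iota,i):\ e\in S,\ \iota(S)=k\}.$$
For fixed $k$ these sets are disjoint, because each $\iota$ is injective. Complete them to a partition of $E$ by adding singletons. With $d=d_0K^f(r+Kg)$, all parts have size at most $d$, and $|E|\le md$. Both $K$ and $\log d$ are at most $g^{O(1)}$, and the running time is as claimed.

If the formula is satisfiable, take a cover with $m$ sets, and select $S^k$ for every set $S$ in it and every color $k$. These parts cover $E$.

Now suppose the formula is unsatisfiable, and select at most $gm$ parts of each color. Call a set $S$ *popular* if $S^k$ is selected for more than $f$ colors. There are at most $Kgm/f=2gm$ popular sets. They leave more than $m$ elements of the set cover instance uncovered, since otherwise there would be a cover with at most $(2g+1)m$ sets.

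Let $e$ be one of these elements. It lies in at most $f$ sets, and each of them has at least $f$ unselected colors. We can therefore choose an injection $\iota$ greedily so that $S^{\iota(S)}$ is unselected for every $S\ni e$. None of the $r+Kg$ triples $(e,\iota,i)$ lies in a selected part of the form $S^k$.

This gives at least $(r+Kg)m$ such triples. The selected singletons cover at most $Kgm$ of them, so at least $rm$ remain uncovered. The system is $g$-resistant. ∎
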